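\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}

\title[Stability and L\'evy processes]{Sharp stability in the symmetrization of L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the symmetrization inequalities of Ba\~nuelos and M\'endez-Hern\'andez, for a L\'evy process killed on leaving an open set, hold with a remainder: the square of the distance from the set to the nearest ellipsoid. No symmetry, scaling or regularity is required of the process. In dimension at least two the exponent is optimal, and the one nondegeneracy hypothesis is necessary.
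\end{abstract}

\maketitle

\section{Introduction}

Throughout, $D$ is a nonempty open subset of $\R^d$ of finite measure $|D|$, $B_r$ is the open ball of radius $r$ about the origin, and $D^*=B_R$ is the ball with $|D^*|=|D|$. A Brownian particle has its best chance of surviving until time $t$ in a set of measure $|D|$ when it starts at the center of $D^*$. This fact lies behind many generalized isoperimetric inequalities, including those of Faber--Krahn and Saint-Venant. Ba\~nuelos and M\'endez-Hern\'andez \cite{BM} extended it to L\'evy processes $X$ with absolutely continuous L\'evy measure. They constructed a rotation invariant process $X^*$, compared the finite dimensional distributions of $X$ and $X^*$, and deduced that the exit times satisfy
\begin{equation}\label{BM}
P^z\{\tau^X_D>t\}\le P^0\{\tau^{X^*}_{D^*}>t\}.
\end{equation}
Drewitz, Sousi and Sun \cite{DSS} later extended the construction to all L\'evy processes and proved companion inequalities for survival among traps. Cases of equality for Brownian motion were studied by Betsakos \cite{Be}.

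What does near equality say about $D$? The sharp answers known to us concern spectral or elliptic quantities, and particular rotation invariant generators. For the Laplacian, Brasco, De Philippis and Velichkov \cite{BDV} proved that the Faber--Krahn and Saint-Venant deficits control the square of the Fraenkel asymmetry. Guerra, Machado and Ramos \cite{GMR} gave a direct proof. Acampora, Lamboley and Mazari-Fouquer \cite{ALM} obtained the same exponent in Talenti's inequality, and so for the expected lifetime of Brownian motion, improving on Kim \cite{Kim}. For the fractional Laplacian, larger exponents were found in \cite{BCV,Kim}, and the exponent $2$ was reached by Goldman, Novaga and Ruffini \cite{GNR} through the Caffarelli--Silvestre extension. See also \cite{QFR}, which treats logarithmic Laplacians.

In this paper we prove the sharp quantitative form of \eqref{BM} itself, at each fixed time and for general L\'evy processes:
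\begin{equation}\label{surv}
P^z\{\tau^X_D>t\}\le P^0\{\tau^{X^*}_{D^*}>t\}-c\,\cA(D)^2 .
\end{equation}
Here
\[
\cA(D)=\inf\big\{|D\triangle E|/|D| : E \text{ an ellipsoid},\ |E|=|D|\big\}.
\]
The Fraenkel asymmetry, in which $E$ ranges over balls, is denoted by $\cA_0(D)$.

We first describe the processes. Let $X$ be any L\'evy process in $\R^d$, with drift $b$, covariance matrix $\A$ and L\'evy measure $\nu$, and let $\tau_D^X=\inf\{t\ge0:X_t\notin D\}$. Write $\phi$ for the density of the absolutely continuous part of $\nu$. The symmetric decreasing rearrangement of $f\geq0$ is $f^*=\int_0^\infty \I_{\{f>\lambda\}^*}\,d\lambda$. As in \cite{BM,DSS}, the \emph{symmetrization} $X^*$ is the L\'evy process with triple
\[
(0,\ aI_d,\ \phi^*(y)\,dy),\qquad a=(\det\A)^{1/d}.
\]
Our only hypothesis is
\begin{equation}\label{N}
a>0,\quad\text{or}\quad \phi^*\text{ is not constant on }B_{2R}\setminus\{0\}.
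\end{equation}
It holds for every $R$ unless $X^*$ is constant or is a compound Poisson process whose jump density is flat near the origin.

Our main results follow. In both, $0<t'\le t''<\infty$ are given, and $c>0$ depends only on $X^*$, $R$, $t'$ and $t''$.

\begin{theorem}\label{fdd}
Assume \eqref{N}. Let $f_1,\dots,f_m$ be bounded, nonnegative, lower semicontinuous functions vanishing outside $D$. If $t'\le t_1\le t''$, $t_1\le\dots\le t_m$ and $z\in D$, then
\begin{multline*}
E^z\Big[\prod_{i=1}^m f_i(X_{t_i});\,\tau_D^X>t_m\Big]
\le E^0\Big[\prod_{i=1}^m f^*_i(X^*_{t_i});\,\tau_{D^*}^{X^*}>t_m\Big]\\
-c\,\cA(D)^2\int_{D^*}E^x\Big[\prod_{i=1}^m f^*_i(X^*_{t_i-t_1});\,\tau_{D^*}^{X^*}>t_m-t_1\Big]dx .
\end{multline*}
If $X=X^*$, the same holds with $\cA_0(D)$ in place of $\cA(D)$.
\end{theorem}

The choice $m=1$, $f_1=\I_D$ gives \eqref{surv}. When the starting point is also integrated, measurability is enough.

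\begin{theorem}\label{bil}
Assume \eqref{N}. If $f,g$ are bounded nonnegative Borel functions vanishing outside $D$ and $t'\le t\le t''$, then
\begin{multline*}
\int g(x)\,E^x\big[f(X_t);\tau_D^X>t\big]dx\\
\le \int g^*(x)\,E^x\big[f^*(X^*_t);\tau^{X^*}_{D^*}>t\big]dx-c\,\cA(D)^2\|f\|_1\|g\|_1 .
\end{multline*}
If $X=X^*$, the same holds with $\cA_0(D)$ in place of $\cA(D)$.
\end{theorem}

\begin{remark}
Ellipsoids are unavoidable. If $\Psi$ is linear and $|\det\Psi|=1$, then $X=\Psi X^*$ has symmetrization $X^*$, and \eqref{BM} is an equality for $D=\Psi B_R$ and $z=0$.
\end{remark}

Neither the exponent nor the hypothesis can be improved.

\begin{theorem}\label{opt}
Let $d\ge2$, and fix $X^*$ and $R$.
\begin{enumerate}
\item If \eqref{N} holds and $t'<t''$, then Theorem \ref{bil} fails for every exponent smaller than $2$, even when $X=X^*$.
\item If \eqref{N} fails, there is a process $X$ with symmetrization $X^*$ for which \eqref{BM} is an equality when $D$ is a cube, for all $t$ and all $z\in D$.
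\end{enumerate}
\end{theorem}

For Brownian motion the exponent in \eqref{surv} is optimal as well. We claim no optimality when $d=1$, and we do not compute $c$.

The proofs use two known stability theorems. One is the inequality of Fusco, Maggi and Pratelli \cite{FMP}, which is elementary when $d=1$:
\begin{equation}\label{FMP}
\Per(E)\ge \big(1+c_d\,\cA_0(E)^2\big)\Per(E^*),\qquad 0<|E|<\infty .
\end{equation}
The other is due to Christ \cite[Theorem 1]{Ch}.

\begin{theorem}\label{christ}
Let $\gamma>0$. Suppose that the radii $r_j\in(0,\infty)$ of $E_1^*,E_2^*,E_3^*$ satisfy $\min r_j\ge\gamma\max r_j$, and $r_k\le(1-\gamma)(r_i+r_j)$ for every permutation $(i,j,k)$. Then
\[
\int_{E_3^*}\I_{E_1^*}*\I_{E_2^*}-\int_{E_3}\I_{E_1}*\I_{E_2}\ge c_{d,\gamma}\inf\max_j|E_j\triangle(\Psi E_j^*+x_j)|^2,
\]
where the infimum is over linear maps with $|\det\Psi|=1$ and points with $x_3=x_1+x_2$.
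\end{theorem}

Applied to a single long jump, Theorem \ref{christ} shows that the level sets of a survival function are nearly ellipsoids on average. The difficulty is to pass from these sets to $D$ without losing a power. We do so with a barrier, which shows that the process rarely exits $D$ at a point well inside the ellipsoid. The same barrier shows that the short jumps of $X$ and $X^*$ can be coupled so as to stay close.

The paper is arranged as follows. In \S2 we reduce the theorems to an estimate for the heat content. We prove this estimate in \S3 when $X^*$ is compound Poisson, in \S4 when it has a Gaussian part, and in \S5 in the remaining case. Applications and the proof of Theorem \ref{opt} are in \S6. The barrier and the coupling are constructed in the appendix, \S7.

\section{Reduction to the heat content}

We write $B=D^*$ and $\ip{f,g}=\int fg$, and identify a radial function with its profile. The letters $c,C$ denote positive constants depending only on $X^*,R,t',t''$. A hat denotes an adjoint; a star never does. Two standard facts are used without comment. By quasi-left continuity, almost surely $\tau^X_D>t$ if and only if the closure of $X_{[0,t]}$ lies in $D$. Also, a symmetric L\'evy process has positive probability of staying in a given ball about its starting point for a given time.

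Let $\cC$ be the cone of bounded, integrable, nonnegative, radially nonincreasing functions. For $f\geq0$ and $w\in\cC$, write $f\prec w$ if $\int_Ef\le\int_{E^*}w$ whenever $|E|<\infty$. Equivalently, $\ip{f^*,\zeta}\le\ip{w,\zeta}$ for all $\zeta\in\cC$. This relation implies $gf\prec g^*w$, and $\int(f-\alpha)_+\le\int(w-\alpha)_+$ for $\alpha\ge0$. Put $T_tf(x)=E^x[f(X_t);\tau_D^X>t]$, and define $T_t^*$ likewise from $X^*$ and $B$.

The next proposition is essentially contained in \cite{BM,DSS}.

\begin{proposition}\label{comp}
$T_t^*$ preserves $\cC$. If $f\prec w$, then $T_tf\prec T_t^*w$ and $\widehat T_tf\prec T_t^*w$.
\end{proposition}

\begin{proof}
Riesz's inequality gives $k*f\prec k^**w$ for integrable $k\ge0$, and clearly $\mu*f\prec w$ for any probability measure $\mu$. Write $X$ as an independent sum of its Gaussian part (if $a>0$), a compound Poisson process with L\'evy density $\phi\wedge n$, and a remainder. Letting $n\to\infty$, we get $P_tf\prec P_t^*w$ for the free semigroups. The same limit shows that the law of $X^*_t$ consists of a radially nonincreasing density and possibly an atom at $0$.

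Thus, with $s=2^{-n}t$,
\[
T_tf\le(\I_DP_s)^{2^n}\I_Df\prec(\I_{\overline B}P^*_s)^{2^n}\I_{\overline B}w\ \downarrow\ E^{\,\cdot}\big[w(X^*_t);X^*_{[0,t]}\subset\overline B\big].
\]
The limit belongs to $\cC$. It equals $T_t^*w$ a.e., because the starting points for which a given path stays in $\overline B$ form a convex set, and from its interior points the path stays in $B$. Exhausting $B$ by closed balls shows that $T^*_tw$ is radially nonincreasing everywhere. The statement for $\widehat T_t$ follows by duality.
\end{proof}

We now split off a compound Poisson part of $X$. If $a>0$, put $N=1$. If $a=0$, use \eqref{N} to fix $0<\rho_1<\rho_2<2R$ with $\phi^*(\rho_1)>\phi^*(\rho_2)$, and put
\begin{equation}\label{eta}
\eta=\tfrac1{10}\min(\rho_1,2R-\rho_2)<\tfrac1{10}R,\qquad N=\phi^*(\eta).
\end{equation}
Let $k=\phi\wedge N\in L^1$, and let $Y$ be obtained from $X$ by removing an independent compound Poisson process with L\'evy density $k$. Its symmetrization $Y^*$ has L\'evy density $\phi_0=(\phi^*-N)_+$. This has bounded support, and vanishes outside $B_\eta$ if $a=0$.

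Let $S_s,S_s^*$ be the killed semigroups of $Y$ in $D$ and of $Y^*$ in $B$. Let $Jf(x)=\int f(x+y)k(y)\,dy$ and $J^*f=k^**f$. Set
\[
\ell=\frac{t'}{16},\qquad u=\int_0^\ell\widehat S_s1\,ds,\qquad v=\int_0^\ell(\ell-s)\,\widehat S_s1\,ds .
\]
Define $\tilde u,\tilde v$ in the same way from $S_s$, and $u_B,v_B$ from $S_s^*$. Then $u,\tilde u\prec u_B$ and $v,\tilde v\prec v_B$. The quantity we shall work with is
\begin{equation}\label{delta}
\delta_0=\int_0^{2\ell}\big(\ip{1,S_s^*1}-\ip{1,S_s1}\big)\,ds+\big(\ip{u_B,J^*u_B}-\ip{u,J\tilde u}\big),
\end{equation}
in which both differences are nonnegative.

\begin{proposition}\label{red}
Let $f\prec f_B$ and $g\prec g_B$, where $f,g$ vanish outside $D$ and $f_B,g_B\in\cC$ vanish outside $B$. For $t'\le t\le t''$,
\[
\ip{g_B,T_t^*f_B}-\ip{g,T_tf}\ge c\,\delta_0\,\|f_B\|_1\|g_B\|_1 .
\]
\end{proposition}

\begin{proof}
We may assume that $\|f_B\|_1=\|g_B\|_1=1$.

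Suppose first that $\phi\ne0$. Conditioning on the times of the removed jumps,
\[
T_t=e^{-t\|k\|_1}\sum_{n\ge0}\int_{s_0+\dots+s_n=t}S_{s_0}JS_{s_1}\cdots JS_{s_n}\,ds_1\cdots ds_n,
\]
and similarly for $T_t^*$. Each term contributes a nonnegative amount to the difference.

Fix $\rho<R/4$ with $k^*\ge c$ on $B_{4\rho}$, and let all times be at most $t''$. The function $S_s^*f_B\in\cC$ has mass at least $c$ in $B_\rho$, so $J^*S_s^*f_B\ge c$ on $B_{3\rho}$. If $w\ge c$ on $B_r$, with $2\rho\le r\le R$, then $S_s^*w\ge c'$ on $B_{r-\rho}$ and $J^*S_s^*w\ge c''$ on $B_{r+\rho}$. Hence a fixed number $n_0$ of factors $J^*S^*_s$ turns $f_B$ and $g_B$ into functions bounded below on $B$.

The terms with $n=2n_0$ and $n=2n_0+1$ have the form $\ip{G,MF}$, with $M=S_s$ and $M=S_sJS_{r}$ respectively. Here $F\prec F_B$ and $G\prec G_B$, where $F_B-c\I_B$ and $G_B-c\I_B$ lie in $\cC$. If $H\prec H_B$, and these functions vanish outside $D$ and $B$ respectively, then
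\[
\ip{H_B,F_B}-\ip{H,F}\ge\ip{H_B-H^*,F_B}\ge c\int(H_B-H).
\]
Using this once for $F$ and once for $G$ gives
\[
\ip{G_B,M^*F_B}-\ip{G,MF}\ge c\big(\ip{1,M^*1}-\ip{1,M1}\big).
\]
Integrate over $s\le2\ell$ in the first case and over $s,r\le\ell$ in the second. The other times range over a simplex of volume at least $c$, and the assertion follows.

Suppose now that $\phi=0$. Then $Y=X$, $J=0$, and $X^*$ is a Brownian motion. Put $p=(R^2-|x|^2)_+$ and
\[
\cD_s(\zeta)=\ip{\zeta,T_s^*f_B-(T_sf)^*}.
\]
This is linear in $\zeta$. By Proposition \ref{comp}, $\cD_{s+r}(\zeta)\ge\cD_s(T_r^*\zeta)\ge0$ for $\zeta\in\cC$.

At times in $[t'/16,t'']$ the Dirichlet heat kernel of $B$ is at least $c\,p(x)p(y)$. The nonnegative radial function $-|x|^{-1}(T_r^*g_B)'$ solves the heat equation in a ball of $\R^{d+2}$, and so has boundary values at least $c$ at those times. By the maximum principle it is at least $c$ throughout the ball for $r\in[t'/8,t'']$. That is, $T_r^*g_B-cp\in\cC$. Since also $2R^2p-p^2\in\cC$, for $t\in[t'/4,t'']$ and $s\le t/2$ we have
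\[
\cD_s(p)+\cD_s(p^2)\le C\,\cD_t(g_B).
\]
Now $p^2\in H^2(B)\cap H^1_0(B)$ and $\Delta p^2=8R^2-(8+4d)p$ in $B$. Divide the inequality $\cD_{s+r}(p^2)-\cD_s(p^2)\ge\cD_s(T_r^*p^2-p^2)$ by $r$, integrate over $0<s<t/2-r$, and let $r\to0$. The result is $\int_0^{t/2}\cD_s(\I_B)\,ds\le C\,\cD_t(g_B)$. Therefore
\[
\int_0^{t/2}\big(\ip{1,T_s^*f_B}-\ip{1,T_sf}\big)ds\le C\big(\ip{g_B,T_t^*f_B}-\ip{g,T_tf}\big).
\]
The same inequality holds for the adjoint semigroup. Applied at time $s\in[t'/4,t'/2]$, with $(\I_D,f)$ in place of $(f,g)$, it bounds the integrand on the left from below by $c\,\delta_0$.
\end{proof}

It thus suffices to prove the following.

\begin{proposition}\label{key}
Under \eqref{N}, $\cA(D)^2\le C\delta_0$. If $X=X^*$, then $\cA_0(D)^2\le C\delta_0$.
\end{proposition}

In \S\S3--5, $\delta$ is any positive number with $\delta\ge\delta_0$. Since $\cA_0\le2$, we may assume that $\delta$ is small. We may also apply a volume preserving affine map to $D$ and its linear part to $X$, since this changes neither $X^*$ nor $\delta_0$. We shall show that, after such a change,
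\begin{equation}\label{goal}
|B\setminus D|\le C\sqrt\delta .
\end{equation}

\section{Stability in the compound Poisson case}

In this section $a=0$. The first two results do not require $\phi$ to be integrable and will be used again in \S5. Let
\[
\Lambda=[R-5\eta,R+\eta],\qquad q(x)=\big|\Lambda\cap(|x|,\infty)\big| .
\]
We shall use the elementary bound
\begin{equation}\label{shell}
|E|^2\le C\int_E\min\big(\big||x|-r\big|,\eta\big)\,dx\qquad(0\le r\le R,\ |E|\le2|B|),
\end{equation}
which follows by discarding the shell $||x|-r|<c|E|$.

\begin{proposition}\label{bulk}
After a volume preserving affine change of variables,
\[
\ip{q,u_B-u}+\ip{q,v_B-v}\le C\delta .
\]
If $X=X^*$, the ellipsoid that this change carries to $B$ differs from a ball by a set of measure at most $C\sqrt\delta$.
\end{proposition}

\begin{proof}
We have
\begin{equation}\label{chain}
\ip{u,J\tilde u}\le\ip{u^*,J^*\tilde u^*}\le\ip{u^*,J^*u_B}\le\ip{u_B,J^*u_B}\le \ip{u,J\tilde u}+\delta .
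\end{equation}
If $R-\eta\le r\le R$ and $\rho_1\le\rho\le\rho_2$, then $\Lambda\subset(|r-\rho|,r+\rho)$ by \eqref{eta}. So the radial derivative of $\I_{B_r}*\I_{B_\rho}$ is at most $-c$ on $\Lambda$, which means that
\begin{equation}\label{slope}
\I_{B_r}*\I_{B_\rho}-cq\in\cC .
\end{equation}
Since $u_B(R-\eta)>0$, it follows that $J^*u_B-cq\in\cC$. Then \eqref{chain} gives $\ip{q,u_B-u^*}\le C\delta$.

Next we bound $\ip{q,u^*-u}$. Since $u\prec u_B$ and $\int(u_B-u)\le\delta$, the integral of $u^*$ over $B\setminus B_{R-\eta}$ is at least that of $u_B$, minus $\delta$. Hence $u^*(R-\eta)\ge c_1>0$, and likewise for $\tilde u$.

Let $E_\alpha=\{u>\alpha\}$. Apply the layer cake formula to the first inequality in \eqref{chain}. We find sets $F=\{\tilde u>\alpha'\}$ with $\alpha'<c_1$, and $\Phi=\{\phi>\lambda\}$ with $\phi^*(\rho_2)<\lambda<\phi^*(\rho_1)$, such that
\[
\int_0^\ell\mathcal R(\alpha)\,d\alpha\le C\delta,\qquad\text{where }\ \mathcal R(\alpha)=\int_{E_\alpha^*}\zeta_B-\int_{E_\alpha}\zeta\ge0,
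\]
$\zeta=\I_F*\I_{-\Phi}$ and $\zeta_B=\I_{F^*}*\I_{\Phi^*}$. In particular $\mathcal R(\alpha)\le C\delta$ for some $\alpha<c_1$. By \eqref{eta}, Theorem \ref{christ} applies to $(F,-\Phi,E_\alpha)$. So $F$ and $-\Phi$ differ from $\Psi F^*+x_1$ and $\Psi\Phi^*+x_2$ by sets of measure at most $C\sqrt\delta$. After the change $x\mapsto\Psi^{-1}(x-x_1-x_2)$ we have
\[
\|\zeta-\zeta_B\|_\infty\le C\sqrt\delta .
\]
If $X=X^*$, then $\Phi$ is a ball, and the second assertion follows by scaling.

Now let $E=E_\alpha$ be any level set. Let $r$ be the larger of $R-5\eta$ and the radius of $E^*$, and choose $E'$ with $E\cap B_r\subset E'\subset B_r$ and $|E'|=|E|$. By \eqref{shell},
\[
M(\alpha):=\int_{E^*}q-\int_Eq=\int_{E'}q-\int_Eq\ge c\,|E\setminus B_r|^2 .
\]
From $\zeta\prec\zeta_B$ and \eqref{slope},
\[
\mathcal R(\alpha)\ge\int_{E'}\zeta-\int_E\zeta\ge cM(\alpha)-C\sqrt\delta\,|E\setminus B_r| .
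\]
Thus $M(\alpha)\le C(\mathcal R(\alpha)+\delta)$, and integration gives $\ip{q,u^*-u}\le C\delta$. Finally, $\ip{q,S_s^*1-\widehat S_s1}\ge0$ for each $s$, so $\ip{q,v_B-v}\le\ell\,\ip{q,u_B-u}$.
\end{proof}

We keep these coordinates. Put $U(r)=\int_{B_r}(v_B-v)\ge0$, so that $\int_\Lambda U\le C\delta$. For $\alpha=v_B(r)$ we have $\int(v-\alpha)_+\le\int_{B_r}(v_B-\alpha)$. Subtracting $\int_{B_r}(v-\alpha)$ from both sides gives
\begin{equation}\label{area}
\int_{B_r}\big(v_B(r)-v\big)_++\int_{B_r^c}\big(v-v_B(r)\big)_+\le U(r).
\end{equation}
Let $\Omega=\{|x|>R-4\eta\}$. For $0<\alpha<\|v_B\|_\infty$, let $r_\alpha$ be the radius of $\{v_B>\alpha\}$, and set
\[
G_\alpha=\Omega\cap\big(\{v>\alpha\}\triangle B_{r_\alpha}\big),\qquad M_\alpha=\int_{G_\alpha}\min\big(\big||x|-r_\alpha\big|,\eta\big)dx .
\]
Note that $\|v\|_\infty\le\|v_B\|_\infty$.

\begin{corollary}\label{L1}
$\int M_\alpha\,d\alpha\le C\delta$, and $\int_\Omega\big(|v-v_B|+|u-u_B|\big)\le C\sqrt\delta$.
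\end{corollary}

\begin{proof}
Integrate \eqref{area} over $r\in\Lambda$ and use the layer cake formula. Each point $x\in G_\alpha$ is counted for all $r\in\Lambda$ between $|x|$ and $r_\alpha$. These $r$ fill an interval of length at least $\min(||x|-r_\alpha|,\eta)$, which gives the first bound. By \eqref{shell}, $\int_\Omega|v-v_B|=\int|G_\alpha|\,d\alpha\le C\sqrt\delta$. The argument for $u$ is the same.
\end{proof}

Suppose now that $\phi$ is integrable. Then $v_B\ge c$ on $B$, because $Y^*$ may not move before time $\ell$. As $v=0$ outside $D$, \eqref{area} gives $c|B_r\setminus D|\le U(r)$ for $r<R$. Averaging over $R-\sqrt\delta<r<R$ proves \eqref{goal}.

\section{Stability in the Gaussian case}

Let $a>0$. By a linear change of variables, which is the identity if $X=X^*$, we may assume that $\A=aI_d$. Let $\nu_Y$ be the L\'evy measure of $Y$, and put
\[
\cE(f)=\frac a2\int|\nabla f|^2+\frac12\iint|f(x+y)-f(x)|^2\,\nu_Y(dy)\,dx .
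\]
Let $\cE^*$ be the corresponding form for $Y^*$. The form of $S^*_s$ is the restriction of $\cE^*$ to $H^1_0(B)$.

\begin{proposition}\label{energy}
$v\in H^1(\R^d)$, and
\[
\int\big(|\nabla v|^2-|\nabla v^*|^2\big)+\int|\nabla(v^*-v_B)|^2\le C\delta .
\]
Moreover, $v_B'\le-2c_0$ on $(R-\eta_0,R)$ for some constants $c_0>0$ and $0<\eta_0<R/2$.
\end{proposition}

\begin{proof}
Since $\ip{\widehat S_s1,S_r1}=\ip{1,S_{s+r}1}$, each of $\ip{u,\tilde u}$, $\ip{v,\tilde v}$, $\ip{v,\tilde u}$, $\ip{u,\tilde v}$ is within $C\delta$ of its value for the ball. Hence $\|u-\tilde u\|_2^2\le2\|u_B\|_2^2-2\ip{u,\tilde u}\le C\delta$, and likewise for $v$. It follows that
\[
\ip{v,u}=\ip{v,\tilde u}+\ip{\tilde v,u}-\ip{\tilde v,\tilde u}+\ip{v-\tilde v,u-\tilde u}\ge\ip{v_B,u_B}-C\delta .
\]
As $s\to0$, $(v-\widehat S_sv)/s\to\ell\,\I_D-u$ in $L^2$. The free semigroup of $Y$ dominates $S_s$, so Plancherel's theorem and Fatou's lemma give
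\[
\cE(v)\le\ip{v,\ell-u}\le\ip{v_B,\ell-u_B}+C\delta=\cE^*(v_B)+C\delta .
\]
In particular $v\in H^1$ and $v^*\in H^1_0(B)$. Since $v\prec v_B$ and $\int(v_B-v)\le C\delta$, we also have $\cE^*(v^*,v_B)=\ip{v^*,\ell-u_B}\ge\cE^*(v_B)-C\delta$. Therefore
\[
\cE(v)-\cE^*(v^*)+\cE^*(v^*-v_B)\le C\delta .
\]
The jump part of the energy does not increase under rearrangement, by Riesz's inequality. This proves the first assertion.

By \eqref{mod} in the appendix, $v_B$ is Lipschitz. So the vector field
\[
F(x)=\int\!\!\int_0^1(1-\theta)\,y\,\big(y\cdot\nabla v_B(x+\theta y)\big)\,d\theta\,\phi_0(y)\,dy
\]
is continuous, being the convolution of an integrable kernel with a bounded function. By Taylor's formula, the radial field $\frac a2\nabla v_B+F$ has divergence $u_B-\ell$ in $B$, which is bounded. Thus $v_B'$ extends continuously to $(0,R]$.

Let $\tau$ be the exit time of $Y^*$ from $B$. For a suitable $\sigma$, the process $|Y_s^*|^2-\sigma^2s$ is a martingale, so
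\[
R^2-|x|^2\le\sigma^2E^x[\tau\wedge s]+R^2P^x\{\tau>s\}\le(\sigma^2+R^2/s)\,E^x[\tau\wedge s].
\]
Taking $s=\ell/2$ gives $v_B\ge c(R^2-|x|^2)$. Hence $v_B'(R-)<0$.
\end{proof}

We now carry the asymmetry from an interior level set out to $D$. This idea is due to Guerra, Machado and Ramos \cite{GMR}. The version below keeps the center fixed, and so needs only \eqref{FMP}.

Let $\mathcal G$ be the set of $r\in(R-\eta_0,R)$ at which $(v^*)'(r)\le-c_0$. By Proposition \ref{energy}, $|\mathcal G|\ge\eta_0-C\delta$. There is a nondecreasing $c_0^{-1}$-Lipschitz function $\Theta$ with $\Theta(v^*(r))=|\mathcal G\cap(r,R)|$. Put $h=\Theta(v)$ and $E_\lambda=\{h>\lambda\}$. For $0\le\lambda<|\mathcal G|$, the radius of $E_\lambda^*$ lies between $R-\lambda-C\delta$ and $R-\lambda$.

Apply the P\'olya--Szeg\H o inequality to $\Theta_1(v)$, where $\Theta_1'=(c_0^{-2}-\Theta'^2)^{1/2}$ and $\Theta_1(0)=0$. Together with Proposition \ref{energy}, this gives $\int|\nabla h|^2\le\int|\nabla h^*|^2+C\delta$. Now $|\nabla h^*|$ takes only the values $0$ and $1$, and the set $Z=\{0<h<|\mathcal G|\}$ has measure at most $\int|\nabla h^*|+C\delta$. Expanding the square and using the coarea formula,
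\begin{equation}\label{eik}
\int_Z(|\nabla h|-1)^2+2\int_0^{|\mathcal G|}\big(\Per(E_\lambda)-\Per(E_\lambda^*)\big)d\lambda\le C\delta .
\end{equation}

Let $e(\lambda)=|E_\lambda\setminus B_{R-\lambda}|$. By \eqref{eik} and \eqref{FMP}, after a translation there is $\lambda_0\in(0,|\mathcal G|)$ with $e(\lambda_0)\le C\sqrt\delta$. Put $W=\{h>R-|x|\}$ and $g=\min(h,R-|x|)$. Then $e(\lambda)=|W\cap E_\lambda|-|W\cap B_{R-\lambda}|$. Also $|\nabla g|=1$ a.e.\ on $W$, and $\nabla g=\nabla h$ a.e.\ off $W$. For $0\le\lambda<\lambda_0$, \eqref{eik} therefore gives
\begin{align*}
e(\lambda)-e(\lambda_0)&\le C\sqrt\delta+\int_{\{\lambda<h\le\lambda_0\}}|\nabla h|-\int_{\{\lambda<g\le\lambda_0\}}|\nabla g|\\
&=C\sqrt\delta+\int_\lambda^{\lambda_0}\big(\Per(E_s)-\Per(E_s\cap B_{R-s})\big)ds .
\end{align*}
By the isoperimetric inequality, $\Per(E_s\cap B_{R-s})\ge\Per(E_s^*)-Ce(s)$. So $e(\lambda)\le C\sqrt\delta+C\int_\lambda^{\lambda_0}e$, and Gronwall's lemma yields $e(0)\le C\sqrt\delta$. Since $E_0\subset D$ and $|D\setminus E_0|\le C\delta$, we obtain \eqref{goal}.

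\section{Stability for L\'evy processes: Proofs of Theorems \ref{fdd} and \ref{bil}}

It remains to treat $a=0$ and $\int\phi_0=\infty$. We use the coordinates and notation of \S3, and the three propositions of the appendix. Let $L,L^*$ be the generators of $Y,Y^*$. Let $V$ be the scale function \eqref{V}, for which now $V(0+)=0$, and let $\varrho(x)=||x|-R|$.

\subsection*{A weighted estimate}
We first strengthen Corollary \ref{L1} to
\begin{equation}\label{wL1}
\int_\Omega|v-v_B|\,V(\varrho)^{-1/4}\le C\sqrt\delta .
\end{equation}
Put $\varrho_\alpha=R-r_\alpha$. By Proposition \ref{scale}, $v_B\le CV(\varrho)$, so $\alpha\le CV(\varrho_\alpha)$. We claim that
\[
\int_{G_\alpha}V(\varrho)^{-1/4}\le CM_\alpha^{1/2}V(\varrho_\alpha)^{-1/4}\le CM_\alpha^{1/2}\alpha^{-1/4}.
\]
On $\{\varrho\ge\varrho_\alpha/2\}$ this follows from \eqref{shell}. The rest of $G_\alpha$ has measure at most $CM_\alpha/\varrho_\alpha$. There we use the Cauchy--Schwarz inequality and the bound $\int_{\{\varrho<\varrho_\alpha/2\}}V(\varrho)^{-1/2}\le C\varrho_\alpha V(\varrho_\alpha)^{-1/2}$, which holds because $V(r)/r$ is nonincreasing. Integrating the claim in $\alpha$ gives \eqref{wL1}.

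\subsection*{The coupling}
We measure the distance from $Y$ to $Y^*$ by
\begin{equation}\label{K}
K=\tr\A+\int(|y|^2\wedge4\eta^2)\,\big(\nu_Y(dy)-\phi_0(y)\,dy\big)\ge0 .
\end{equation}
Let $\pi$ be the measure of Proposition \ref{couple}, and write $w=(y-y')\I_{\{|y-y'|\le1\}}$. There is a vector $\beta$ such that
\[
(L-L^*)f(x)=\beta\cdot\nabla f(x)+\tfrac12\tr(\A\nabla^2f(x))+\int\big[f(x+y)-f(x+y')-w\cdot\nabla f(x)\big]d\pi .
\]
Taylor's formula at $x+y'$ and the Cauchy--Schwarz inequality give
\begin{multline}\label{diff}
|(L-L^*)f(x)-\beta\cdot\nabla f(x)|\le CK\big(\|f\|_\infty+\|\nabla^2f\|_\infty\big)\\
+C\sqrt K\Big(\int|\nabla f(x+y)-\nabla f(x)|^2\phi_0(y)\,dy\Big)^{1/2}.
\end{multline}
Realize $(Y,Y^*)$ as one L\'evy process in $\R^{2d}$ with L\'evy measure $\pi$, with both components starting at the same point. Then $Y-Y^*$ is the sum of the drift $\beta s$, a martingale of variance at most $CKs$, and jumps arriving at rate at most $CK$. By Doob's inequality, $\Xi=\sup_{s\le\ell}|Y_s-Y_s^*|$ satisfies
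\begin{equation}\label{Xi}
E[\Xi\wedge1]\le C\big(|\beta|+\sqrt K+K\big).
\end{equation}

\subsection*{Testing with the barrier}
Let $\tau=\tau^Y_D$. For smooth $f$ vanishing outside $B$, put
\[
\Pi(f)=\int_0^\ell\!\int_{\R^d}E^x[f(Y_\tau);\tau\le s]\,dx\,ds .
\]
Dynkin's formula gives $\Pi(f)=\ell\int f-\ip{u,f}+\ip{v,Lf}$. The same expression for $Y^*$ and $B$ vanishes. Subtracting,
\begin{equation}\label{id}
\Pi(f)=\ip{u_B-u,f}+\ip{v-v_B,L^*f}+\ip{v,(L-L^*)f}.
\end{equation}

Let $\alpha_0=v_B(R-4\eta)$ and $\bar v=v_B\wedge\alpha_0$. Since $v_B$ is positive in $B$ and tends to $0$ at $\partial B$, we can fix $0<\eta'<\eta/4$ with $v_B(R-\eta/2)>v_B(R-2\eta')$. Fix a smooth $\psi_1\in\cC$ whose radial derivative is negative exactly on $(R-\eta,R-\eta')$.

For $r$ in that interval, $\I_{B_r}*\psi_1$ has Laplacian $|\partial B_r|\psi_1'(r)<0$ at the origin, and negative radial derivative on $(0,2\eta]$. A set of levels of $\bar v$ of positive measure has radii in that interval. Hence $H_1=\bar v*\psi_1$ satisfies
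\begin{equation}\label{H1}
-H_1'(r)\ge cr,\qquad 0\le r\le2\eta .
\end{equation}

Let $\psi$ be the barrier of Proposition \ref{barrier}, with $\ep$ to be chosen. The constants below do not depend on $\ep$. We estimate the terms of \eqref{id} for $f=\psi$.

The function $L^*\psi$ vanishes unless $R-3\eta<|x|<R+\eta$. By (a) and (b) of Proposition \ref{barrier}, both $Cq-\psi$ and $Cq+L^*\psi$ belong to $\cC$. Since $u\prec u_B$ and $v\prec v_B$, Proposition \ref{bulk} gives
\begin{equation}\label{e1}
\ip{u_B-u,\psi}+\ip{v-v_B,L^*\psi}\le C\delta .
\end{equation}

In the last term of \eqref{id} write $v=\bar v+(v-\bar v)$. Let $H=\bar v*\psi$. By (a), $\psi-c\psi_1\in\cC$, so $H$ also satisfies \eqref{H1}. Hence $H(0)-H(y)-c(|y|^2\wedge4\eta^2)$ is nonnegative and radially nondecreasing. Its integral against $\nu_Y$ is therefore at least its integral against $\phi_0$, and
\begin{equation}\label{e2}
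\ip{\bar v,(L-L^*)\psi}=(L-L^*)H(0)\le-cK .
\end{equation}

Outside $\Omega$ we have $\bar v=\alpha_0$, $L^*\psi=0$, and
\[
0\le-L\psi\le C\nu_Y\{|y|\ge2\eta\}\le CK .
\]
Also $U(R-4\eta)\le C\sqrt\delta$, because $U\ge0$ is Lipschitz and $\int_\Lambda U\le C\delta$. By \eqref{area},
\begin{equation}\label{e3}
\int_{\Omega^c}(v-\bar v)(L-L^*)\psi\le CK\int_{\Omega^c}(\alpha_0-v)_+\le CK\sqrt\delta .
\end{equation}

On $\Omega$ we have $\bar v=v_B$. By \eqref{diff}, properties (a) and (d), Corollary \ref{L1} and \eqref{wL1},
\begin{equation}\label{e4}
\int_\Omega(v-\bar v)(L-L^*)\psi\le C\sqrt\delta\,\big(|\beta|+K/\ep+\sqrt K\big).
\end{equation}
Adding \eqref{e1}--\eqref{e4}, we obtain
\begin{equation}\label{main}
\Pi(\psi)+cK\le C\delta+C\sqrt\delta\,\big(|\beta|+K/\ep+\sqrt K\big).
\end{equation}

To bound the drift, use \eqref{id} with $f=\partial_j\psi_1$. By (a), $|f|\le C\psi$, so $|\Pi(f)|\le C\Pi(\psi)$. By Corollary \ref{L1}, the first two terms on the right are $O(\sqrt\delta)$. By \eqref{diff} and Corollary \ref{L1}, the third is $\beta_jH_1''(0)+O(|\beta|\sqrt\delta+\sqrt K+K)$. Since $H_1''(0)<0$ and $\delta$ is small,
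\[
|\beta|\le C\big(\Pi(\psi)+\sqrt\delta+\sqrt K+K\big).
\]
Insert this in \eqref{main} and choose $\ep=C_*\sqrt\delta$, with $C_*$ so large that the term $C\sqrt\delta K/\ep$ can be absorbed on the left. For small $\delta$ we conclude that
\begin{equation}\label{concl}
\Pi(\psi)+K+|\beta|^2\le C\delta .
\end{equation}

\subsection*{Proof of \eqref{goal}}
Let $Q_s(r)=\int P^x\{Y^*_{[0,s]}\subset B_r\}\,dx$, and let $B_{R'}=(D\cap B)^*$. For the range $\Gamma$ of a path started at $0$, consider the convex sets $\Gamma_r=\{x:x+\Gamma\subset B_r\}\subset B_r$. Then $Q_s(r)=E|\Gamma_r|$.

We have $\Gamma_{r+h}\supset\Gamma_r+B_h$, and $\Gamma_{R/2}\supset B_{R/4}$ if $\Gamma\subset B_{R/4}$. So the Brunn--Minkowski inequality gives
\begin{equation}\label{lower}
Q_s(R)-Q_s(R')\ge c\,|B\setminus D|,\qquad s\le\ell .
\end{equation}
In the other direction, $\Gamma_{R-h}$ contains the points of $\Gamma_R$ at distance more than $h$ from its boundary. Thus $|\Gamma_R|-|\Gamma_{R-h}|\le h\Per(\Gamma_R)\le h\Per(B)$. Consider the event
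\[
\mathcal H_s=\Big\{\sup_{r\le s}|Y^*_r|<R-3\ep-\Xi\Big\}.
\]
Apply the last bound to each path, with $h=3\ep+\Xi$. By \eqref{Xi} and \eqref{concl},
\[
\int P^x(\mathcal H_s)\,dx\ge Q_s(R)-C\sqrt\delta .
\]

On $\mathcal H_s\cap\{\tau>s\}$ the process $Y$ stays in $D\cap B$. By Proposition \ref{comp}, this event contributes at most $Q_s(R')$ to the integral.

On $\mathcal H_s\cap\{\tau\le s\}$, let $z$ be the point obtained by moving $Y_\tau$ radially outward by $2\ep$. Then $|z-Y^*_\tau|\le2\ep+\Xi$, so the path $z+Y^*_{\tau+r}-Y^*_\tau$ stays in $B_{R-\ep}$ for $r\le s-\tau$. The strong Markov property of $(Y,Y^*)$ and property (c) of the barrier give
\[
\int_0^{\ell/2}\!\!\int P^x\big(\mathcal H_s\cap\{\tau\le s\}\big)dx\,ds\le\frac C\ep\int E^x[\psi(Y_\tau);\tau\le\ell/2]\,dx\le\frac{C\,\Pi(\psi)}\ep\le C\sqrt\delta .
\]
Therefore $\int_0^{\ell/2}(Q_s(R)-Q_s(R'))\,ds\le C\sqrt\delta$. With \eqref{lower}, this proves \eqref{goal} and completes the proof of Proposition \ref{key}. \qed

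\begin{proof}[Proofs of Theorems \ref{fdd} and \ref{bil}]
Theorem \ref{bil} follows from Propositions \ref{red} and \ref{key}, with $f_B=f^*$ and $g_B=g^*$. For Theorem \ref{fdd}, put
\[
f=f_1T_{t_2-t_1}\big(f_2\cdots T_{t_m-t_{m-1}}f_m\big),\qquad f_B=f^*_1T^*_{t_2-t_1}\big(f^*_2\cdots T^*_{t_m-t_{m-1}}f^*_m\big).
\]
Then $f\prec f_B$. Let $g$ be the uniform probability density on a small ball about $z$. Since $T^*_{t_1}f_B\in\cC$, the two propositions give
\[
\ip{g,T_{t_1}f}\le T_{t_1}^*f_B(0)-c\,\cA(D)^2\|f_B\|_1,
\]
with $\cA_0$ in place of $\cA$ if $X=X^*$. The left side in Theorem \ref{fdd} is $T_{t_1}f(z)$. It is lower semicontinuous in $z$ by Fatou's lemma, so we may shrink the ball to $z$.
\end{proof}

\section{Some applications}

We assume \eqref{N} in the three corollaries. In each, $\cA$ may be replaced by $\cA_0$ when $X=X^*$.

Let $W$ be continuous on $D$ with $0\le W\le M$, and let $W_*=M-((M-W)\I_D)^*$ be its symmetric increasing rearrangement on $D^*$.

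\begin{corollary}
For $f$ as in Theorem \ref{fdd}, $z\in D$ and $t'\le t\le t''$,
\begin{multline*}
E^z\Big[f(X_t)\,e^{-\int_0^tW(X_s)ds};\tau_D^X>t\Big]\\
\le E^0\Big[f^*(X^*_t)\,e^{-\int_0^tW_*(X^*_s)ds};\tau_{D^*}^{X^*}>t\Big]-c\,e^{-Mt}\cA(D)^2\|f\|_1 .
\end{multline*}
\end{corollary}

\begin{proof}
Write the exponential as $e^{-Mt}\exp\int_0^t(M-W)(X_s)\,ds$ and expand it in a power series. Theorem \ref{fdd} applies to the term of order zero. The other terms satisfy the inequality without remainder, by Proposition \ref{comp} and the proof just given.
\end{proof}

Integrating \eqref{surv} and Theorem \ref{bil} in time gives estimates for the moments of the lifetime and for the torsional rigidity.

\begin{corollary}
For $0<p<\infty$ and $z\in D$, with $c=c(X^*,R,p)>0$,
\begin{align*}
E^z\big[(\tau_D^X)^p\big]&\le E^0\big[(\tau_{D^*}^{X^*})^p\big]-c\,\cA(D)^2,\\
\int_DE^x\tau_D^X\,dx&\le\int_{D^*}E^x\tau^{X^*}_{D^*}\,dx-c\,\cA(D)^2 .
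\end{align*}
\end{corollary}

Let $\lambda_1(D,X)=-\lim_{t\to\infty}t^{-1}\log\|T_t\|$, where the norm is that of operators on $L^2$. For symmetric $X$ this is the bottom of the Dirichlet spectrum. For Brownian motion and for the isotropic stable processes, the next result is the sharp Faber--Krahn inequality of \cite{BDV} and \cite{GNR}, respectively.

\begin{corollary}[Sharp Faber--Krahn inequality for L\'evy processes]
With $c=c(X^*,R)>0$,
\[
\lambda_1(D,X)\ge\lambda_1(D^*,X^*)+c\,\cA(D)^2 .
\]
\end{corollary}

\begin{proof}
If $\|f_n\|_2=1$ and $\|f_n\|_1\to0$, then $\|h*f_n\|_2\to0$ for every $h\in L^1$. Hence
\[
\limsup\|T_1^*f_n\|_2\le P^0\{X_1^*=0\}<\ip{1,T_1^*1}/|B|\le\|T_1^*\| .
\]
So there is $\theta>0$ such that $\ip{g^*,T_1^*f^*}\le\|T_1^*\|-\theta$ whenever $\|f\|_2=\|g\|_2=1$ and $\min(\|f\|_1,\|g\|_1)<\theta$. Theorem \ref{bil} now gives $\|T_1\|\le\|T_1^*\|-c\,\cA(D)^2$. Finally, $\lambda_1(D,X)\ge-\log\|T_1\|$, with equality for $(D^*,X^*)$.
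\end{proof}

\begin{proof}[Proof of Theorem \ref{opt}]
(1) Let $X=X^*$, and define $\cE^*$ and $V$ with $\phi^*$ in place of $\phi_0$. Take a smooth divergence free vector field, not everywhere tangent to $\partial B$, supported in a small ball $O$ about a point of $\partial B$. Let $\Psi_\ep$ be its flow and $D_\ep=\Psi_\ep B$. Then $|D_\ep|=|B|$, and $|D_\ep\triangle B|$ is comparable to $|\ep|$.

Every ellipsoid $E$ with $|E|=|B|$ satisfies $|E\triangle B|\le C|(E\triangle B)\setminus O|$. For $E$ near $B$ this follows by linearization, since a quadratic polynomial that vanishes on an open part of the sphere vanishes on all of it. Otherwise it follows by compactness. Consequently $\cA(D_\ep)$ is comparable to $|\ep|$.

By integration in $t$, it now suffices to show that the torsional rigidities of $B$ and $D_\ep$ differ by $O(\ep^2)$. Let $w(x)=E^x\tau^{X^*}_B$ and $w_\ep=w\circ\Psi_\ep^{-1}$. By the variational principle for torsion, this nonnegative difference is at most $\cE^*(w_\ep)-\cE^*(w)$. So it is enough to prove
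\begin{equation}\label{second}
\cE^*(w_\ep)+\cE^*(w_{-\ep})-2\cE^*(w)\le C\ep^2 .
\end{equation}
After a change of variables, the gradient part is smooth in $\ep$. Decompose $\phi^*$ into layers $\I_{B_\rho}$. Those with $\rho\ge4R$ contribute nothing. For the others, the set $\{y:|\Psi_{\pm\ep}(x+y)-\Psi_{\pm\ep}(x)|<\rho\}$ is star shaped, with radial function $\rho(1\pm\ep\, b_\rho(x,\theta)+O(\ep^2))$ and $|b_\rho|\le C$. With $G(r)=r^{d-1}|w(x+r\theta)-w(x)|^2$, the layer contributes at most
\[
C\iint\Big(\ep^2\rho\,G(\rho)+|\ep|\rho\operatorname*{osc}_{|r-\rho|\le C|\ep|\rho}G(r)\Big)d\theta\,dx\le C\ep^2\rho^{d+1}V(\rho).
\]
Here we used \eqref{mod} and the fact that $w\in\cC$ has bounded variation. The integral over the layers is at most $C\ep^2\int_{B_{4R}}|y|V(|y|)\phi^*(y)\,dy$, which is finite by \eqref{int}. This proves \eqref{second}.

For Brownian motion, $P^0\{\tau_{D_\ep}>t\}$ is smooth in $\ep$ and is largest at $\ep=0$. So the exponent in \eqref{surv} cannot be lowered either.

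(2) Here $a=0$ and $\phi^*$ equals a constant $M$ on $B_{2R}$. Let $D$ be the centered cube of volume $|B_R|$. Since $|2D|=|B_{2R}|$, some function $\phi$ with rearrangement $\phi^*$ equals $M$ on $2D=D-D$. For the compound Poisson process with L\'evy density $\phi$, both sides of \eqref{BM} equal $\exp(-t\|\phi\|_1+tM|D|)$.
\end{proof}

\section{Appendix: A barrier and a coupling}

For the process $Y^*$ with triple $(0,aI_d,\phi_0\,dy)$, assumed not to be constant, put
\begin{equation}\label{V}
V(r)=\Big(\frac a{r^2}+\int\Big(1\wedge\frac{|y|^2}{r^2}\Big)\phi_0(y)\,dy\Big)^{-1/2}.
\end{equation}
Then $V$ is nondecreasing and $V(r)/r$ is nonincreasing. If $a>0$, then $V(r)\le Cr$.

\begin{proposition}\label{scale}
Let $\tau^x$ be the exit time of $x+Y^*$ from $B_r$ or from $\overline B_r$, where $r\le R$. Then $E\tau^x\le CV(r-|x|)$ for $|x|<r$, and
\begin{equation}\label{mod}
E|\tau^x-\tau^{x'}|\le CV(|x-x'|).
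\end{equation}
For $0<p<2$ and $r>0$,
\begin{equation}\label{int}
\int_{B_r}|y|^{2-p}V(|y|)^p\phi_0\le C_p\Big(\frac r{V(r)}\Big)^{2-p},\qquad\int_{B_r^c}V(|y|)^p\phi_0\le C_pV(r)^{p-2}.
\end{equation}
\end{proposition}

\begin{proof}
Bogdan, Grzywny and Ryznar \cite[Lemma 2.3 and Proposition 2.4]{BGR} proved that $E^x\tau_{B_r}\le C_dV(r)V(r-|x|)$ for every isotropic L\'evy process with unbounded characteristic exponent. Closed balls are covered by decreasing the radius to $r$. For a compound Poisson process the first bound is trivial, since $V\ge c$. The strong Markov property at $\tau^x\wedge\tau^{x'}$ gives \eqref{mod}.

For \eqref{int}, let $m(r)=\int_{B_r}|y|^2\phi_0\le r^2/V(r)^2$ and $n(r)=\int_{B_r^c}\phi_0\le V(r)^{-2}$. The two integrals are at most $\int_0^rm^{-p/2}\,dm$ and $\int_r^\infty n^{-p/2}\,|dn|$.
\end{proof}

From now on we are in the setting of \S5. The next proof rests on a maximum principle for odd functions. Kulczycki and Ryznar \cite{KR} used this principle to obtain gradient estimates under additional assumptions on the L\'evy density.

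\begin{proposition}\label{barrier}
For $0<\ep<\eta'/10$ there is a smooth $\psi\in\cC$ with the following properties, the constants being independent of $\ep$.
\begin{enumerate}
\item[(a)] $\psi$ vanishes outside $B$ and is constant on $B_{R-2\eta}$. Moreover $|\nabla\psi|\le C$, $|\nabla^2\psi|\le C/\ep$, and $-\psi'\ge c$ on $[R-\eta,R-\eta'/2]$.
\item[(b)] The radial derivative of $L^*\psi$ is at most $C$.
\item[(c)] $\psi(x)\ge c\,\ep\,E^z\big[\tau^{Y^*}_{B_{R-\ep}}\wedge\ell\big]$ whenever $|z|=|x|+2\ep$.
\item[(d)] $\int|\nabla\psi(x+y)-\nabla\psi(x)|^2\phi_0(y)\,dy\le CV(\varrho(x))^{-1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma^2=\int|y|^2\phi_0$ and $\kappa=16\sigma^2/R^2$. Let $\tau$ be the exit time of $Y^*$ from $\overline B_{R-\ep}$, and define
\begin{align*}
\omega(x)&=E^x\int_0^\tau\kappa e^{-\kappa s}ds,\\
\bv(x)&=E^x\int_0^\tau\kappa e^{-\kappa s}\,Y^*_s\,ds=x-E^x\big[e^{-\kappa\tau}Y^*_\tau\big].
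\end{align*}
Then $\omega\in\cC$. The field $\bv$ commutes with orthogonal maps, so it is radial, and it vanishes outside $\overline B_{R-\ep}$. By Dynkin's formula,
\[
E^x\int_0^\tau\kappa e^{-\kappa s}|Y^*_s-x|^2ds\le\sigma^2\omega(x)/\kappa .
\]
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{hopf}
|\bv(x)-x\,\omega(x)|\le\tfrac14R\,\omega(x).
\end{equation}

Let $\bv_\ep$ be the convolution of $\bv$ with a standard radial mollifier supported in $B_\ep$. Fix a smooth radial $\chi$ with $0\le\chi\le1$, $\chi=0$ on $B_{R-2\eta}$, and $\chi=1$ outside $B_{R-\eta}$. Define $\psi$ by
\[
\nabla\psi=-\chi\,\bv_\ep,\qquad\psi=0\ \text{ outside }B .
\]
By \eqref{hopf}, $\psi\in\cC$ and $-\psi'(r)\ge c\,\omega(r+\ep)$ for $r\ge R-\eta$. This gives (a). It also gives $\psi(r)\ge c\,\ep\,\omega(r+2\ep)$ for all $r$, and hence (c). By \eqref{mod}, both $\bv_\ep$ and $\nabla\psi$ have modulus of continuity at most $CV$.

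Let $\cO$ be the cone of bounded Borel functions that are odd in $x_1$ and nonnegative for $x_1>0$. It is preserved by multiplication by radial indicator functions. It is also preserved by the free semigroup of $Y^*$, whose kernel is radially nonincreasing. Let $\tau'$ be the exit time from a closed centered ball. Approximating $\tau'$ from above by exit times along dyadic grids, we see that for $f\in\cO$ the functions
\begin{equation}\label{odd}
E^x[f(Y^*_s);\tau'<s],\qquad E^x[f(Y^*_s);\tau'\ge s],\qquad E^x\big[e^{-\kappa\tau'}f(Y^*_{\tau'})\big]
\end{equation}
belong to $\cO$, the last one provided that $f$ is continuous. In particular the first component of $\bv$ is in $\cO$.

To prove (b), write $\hat x=x/|x|$. By the Markov property,
\[
\big|E^x[\bv(Y^*_s);\tau\ge s]-\bv(x)\big|\le Cs .
\]
By \eqref{odd}, $\hat x\cdot E^x[\bv(Y^*_s);\tau<s]\ge0$. So the radial field $E^x\bv(Y^*_s)-\bv(x)$ has radial component at least $-Cs$. For $|x|>2\ep$ this survives mollification, and therefore $\hat x\cdot L^*\bv_\ep\ge-C$ there. Moreover
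\[
|L^*(\chi\bv_\ep)-\chi L^*\bv_\ep|\le C+C\int|y|V(|y|)\phi_0(y)\,dy\le C
\]
by \eqref{int}. Since $\nabla L^*\psi=-L^*(\chi\bv_\ep)$, (b) follows.

For (d) we first show that
\begin{equation}\label{grad}
|\nabla^2\psi(x_0)|\le C/\varrho(x_0).
\end{equation}
By (a) we may assume that $|x_0|\le R-4\ep$. Put $r=\varrho(x_0)/2$, and let $\tau'$ be the exit time from $\overline B_r$. Let $f$ be a component of $x-\bv_\ep(x)$, let $e$ be a unit vector, and set
\[
F(x)=d\int_{O(d)}f(x_0+Ax)\,(Ae_1\cdot e)\,dA=\frac{d\,x_1}{|x|}\int_{S^{d-1}}f(x_0+|x|\theta)\,(\theta\cdot e)\,d\theta,
\]
both measures being normalized. Then $F(0)=0$ and $\partial_1F(0)=\partial_ef(x_0)$. The strong Markov property and isotropy give $F(x)=E^x[e^{-\kappa\tau'}F(Y^*_{\tau'})]$.

The function $F$ is odd in $x_1$. On the annulus $r\le|x|\le r+\eta$, which contains the exit point, it satisfies $|F(x)|\le C|x_1|/r$. By \eqref{odd}, for $x\in B_r$ with $x_1>0$,
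\[
|F(x)|\le\frac Cr\,E^x\big[e^{-\kappa\tau'}e_1\cdot Y^*_{\tau'}\big]\le\frac Cr\,x_1 .
\]
The last step uses the fact that the first component of $\bv$, constructed for $\overline B_r$, is in $\cO$. This proves \eqref{grad}.

Write $\Delta=|\nabla\psi(x+y)-\nabla\psi(x)|$ and $\varrho=\varrho(x)$. For $|y|<\varrho/2$, \eqref{grad} and the modulus of continuity give $\Delta^2\le CV(|y|)^{3/2}(|y|/\varrho)^{1/2}$. For all $y$ we have $\Delta^2\le CV(|y|)^{3/2}$, because $\nabla\psi$ is bounded. Now (d) follows from \eqref{int} with $p=3/2$ and $r=\varrho/2$.
\end{proof}

The last proof adapts the mass transport proof of Talagrand's inequality; see \cite{CE}.

\begin{proposition}\label{couple}
There is a L\'evy measure $\pi(dy,dy')$ on $\R^d\times\overline B_\eta$ whose marginals, away from the origin, are $\nu_Y$ and $\phi_0\,dy'$, and such that $\int(|y-y'|^2\wedge1)\,d\pi\le CK$.
\end{proposition}

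\begin{proof}
Put $G(y)=|y|^2\wedge4\eta^2$. Pair the singular part of $\nu_Y$ with $y'=0$. By the layer cake formula, it remains to couple Lebesgue measure on each level set $\Phi$ of the density of $\nu_Y$ with Lebesgue measure on $\Phi^*=B_\rho$, where $\rho\le\eta$, at cost at most $C(\int_\Phi G-\int_{B_\rho}G)$.

Suppose first that $\Phi\subset B_{2\rho}$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vi}, there is a convex function $h$ whose gradient carries Lebesgue measure on $B_\rho$ to that on $\Phi$, and whose pointwise Hessian has determinant $1$ a.e.\ on $B_\rho$. Hence $\Delta h\ge d$ there as a distribution, and
\[
\int_{B_\rho}y\cdot\nabla h=\int_{B_\rho}\frac{\rho^2-|y|^2}2\,\Delta h\ge d\int_{B_\rho}\frac{\rho^2-|y|^2}2=\int_{B_\rho}|y|^2 .
\]
Expanding the square gives $\int_{B_\rho}|\nabla h-y|^2\le\int_\Phi G-\int_{B_\rho}G$.

In general, let $\Phi'=(\Phi\cap B_{2\rho})\cup B_s$, with $s\le\rho$ the least radius for which $|\Phi'|=|\Phi|$. Spread $\Phi\setminus B_{2\rho}$ uniformly over $B_s\setminus\Phi$, and then use the coupling for $\Phi'$. The additional cost is at most $C\int_{\Phi\setminus B_{2\rho}}G$. Since $G\ge4\rho^2$ outside $B_{2\rho}$ and $G\le\rho^2$ on $B_s$,
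\[
\frac34\int_{\Phi\setminus B_{2\rho}}G\le\int_\Phi G-\int_{\Phi'}G .
\]
This gives the required bound. The couplings depend measurably on the level, by the uniqueness and stability of optimal plans, so they can be integrated.
\end{proof}

\end{document}
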